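\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\eps}{\epsilon}
\newcommand{\Mob}{\textup{M\"ob}}
\renewcommand{\leq}{\leqslant}
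\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title[Manin's conjecture over function fields]{Counterexamples to the thin set version of Manin's conjecture over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the thin set version of Manin's conjecture is false for smooth Fano varieties over every global function field, even when thin sets may come from inseparable maps. For any $A>1$, we find a smooth Fano hypersurface which has $\gg B^A$ rational points of anticanonical height at most $B$ outside every thin set. For twisted incidence varieties, we identify the accumulating points by a Wronskian condition and count the remaining points. Their number agrees with Peyre's prediction, except in one infinite family, where it is too small. In that family the Manin--Peyre conjecture cannot be repaired by removing any set of points.
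\end{abstract}

\subjclass[2020]{11D45 (primary), 14G05, 14G17, 14J45 (secondary)}
\keywords{Rational points, Manin's conjecture, thin sets, function fields}

\maketitle

\section{Introduction}

Manin's conjecture \cite{FMT}, \cite{BM} predicts that a smooth Fano variety of Picard rank $\rho$ has about $B(\log B)^{\rho-1}$ rational points of anticanonical height at most $B$, once an exceptional set has been discarded. The leading constant was interpreted by Peyre \cite{Pey95}. Batyrev and Tschinkel \cite{BT} discovered that the exceptional set can be Zariski dense, and Peyre \cite{Pey03} then proposed that it is always \textit{thin}. Over number fields, Lehmann, Sengupta and Tanimoto \cite{LST} give strong geometric evidence for this. Lehmann and Tanimoto \cite{LT2} have recently found a counterexample whose anticanonical divisor is big but not ample, and they point out that the case of smooth Fano varieties remains open.

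In this paper, the ground field is a global function field $K$ of characteristic $p$. Here, forms of the conjecture are known for flag varieties \cite{Pey12}, toric varieties \cite{Bou} and hypersurfaces in many variables \cite{Lee}. M\^anz\u{a}\c{t}eanu \cite{Man} extends the thin set version to this setting and supports it with the example of the Hilbert scheme of two points in the plane. However, Fano varieties in characteristic $p$ can carry unexpectedly large families of curves, and Ellenberg, Satriano and Zureick-Brown \cite[Remark 4.15]{ESZ} observe that the correct form of the conjecture is not settled. Beheshti, Lehmann, Riedl and Tanimoto \cite{BLRT} construct weak del Pezzo surfaces on which a Zariski dense set of points grows faster than linearly. These sets are images of inseparable maps, and so they are still thin. The same authors remark that Shioda's hypersurfaces point to further difficulties in higher dimensions. The most recent formulations, due to Lehmann and Tanimoto \cite{LT1}, \cite{Tan}, allow inseparable maps in the definition of a thin set and are restricted to globally $F$-regular varieties. The question of weakening the hypotheses is raised in \cite[Section 4]{LT1}.

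We shall show that for smooth Fano varieties over $K$ the thin set version is false, both in the power of $B$ and in the leading constant. For a set $S$ of rational points and an anticanonical height $H$, we write
$$N(S,B)=\#\{P\in S: H(P)\leq B\},\qquad Z_H(S,s)=\sum_{P\in S}H(P)^{-s}.$$
Lower bounds for $N(S,B)$ are asserted for all sufficiently large $B$, with constants that may depend on $S$. Throughout, $m\geq 2$ is a power of $p$, and $\bx^{(m)}$ is the vector obtained by raising each coordinate of $\bx$ to the power $m$.

Our first examples are hypersurfaces. Let $\ell=\lfloor N/2\rfloor$, and let $Y_{N,m}\subset\PP^{N-1}$ be given by
\begin{equation}\label{hermitian}
\bx\cdot\by^{(m)}+\bx^{(m)}\cdot\by+z^{m+1}=0,
\end{equation}
where $\bx$ and $\by$ have $\ell$ coordinates each, and $z$ is omitted if $N$ is even. This hypersurface is smooth, and it is Fano when $N\geq m+2$. If $K$ contains $\F_{m^2}$, then by the classification of Hermitian forms over finite fields it is isomorphic to the Fermat hypersurface of degree $m+1$. In Section \ref{sec:fermat}, we prove the following result.

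\begin{theorem}\label{thm:fermat}
Suppose that $m+2\leq N\leq 2m-2$. Then for every thin set $\mathcal{T}\subset Y_{N,m}(K)$, we have
$$N(Y_{N,m}(K)\setminus\mathcal{T},B)\gg B^{A},\qquad\text{where } A=\frac{\lfloor N/2\rfloor-1}{N-m-1}>1.$$
\end{theorem}

Taking $N=m+2$ gives $A=\lfloor m/2\rfloor$, which can be made arbitrarily large over any fixed $K$. The smallest case is the Fermat quintic fourfold over $\F_{16}(t)$, where $\gg B^2$ points survive the removal of any thin set.

We can describe the failure much more precisely for the \textit{twisted incidence varieties}
$$X_{n,m}=\{x_0^my_0+\cdots+x_n^my_n=0\}\subset\PP^n\times\PP^n,\qquad n\geq m.$$
These smooth Fano varieties are among the varieties of unseparated flags studied in \cite{HL}. They are homogeneous under $\SL_{n+1}$, and the first projection makes them projective bundles over $\PP^n$. In particular, they are rational and satisfy weak approximation. We use the anticanonical height
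\begin{equation}\label{height}
H(x,y)=H(x)^{n+1-m}H(y)^n,
\end{equation}
where $H(x)$ is the usual height on $\PP^n(K)$. Fix $t\in K\setminus K^p$. Then $1,t,\ldots,t^{m-1}$ is a basis of $K$ over its subfield of $m$-th powers, and so every $\by\in K^{n+1}$ has a unique expression
\begin{equation}\label{decomposition}
\by=\bw_0^{(m)}+t\bw_1^{(m)}+\cdots+t^{m-1}\bw_{m-1}^{(m)},\qquad \bw_j\in K^{n+1}.
\end{equation}
We define the \textit{rank} of $(x,y)$ to be the dimension of the span of the $\bw_j$. When $m=p$, this is the rank of the Wronskian matrix $(\mathrm{d}^jy_i/\mathrm{d}t^j)_{0\leq i\leq n,\,0\leq j<p}$. For $1\leq r\leq m$, let $\mathcal{R}_r$ be the set of points of $X_{n,m}(K)$ of rank $r$.

\begin{theorem}\label{thm:lowrank}
Suppose that $3\leq m\leq n$. Then for every thin set $\mathcal{T}\subset X_{n,m}(K)$, we have
$$N(X_{n,m}(K)\setminus\mathcal{T},B)\gg B^{(n-1)/(n+1-m)}.$$
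The set $\mathcal{R}_1$ is thin, and the matching upper bound holds whenever $\mathcal{T}\supseteq\mathcal{R}_1$.
\end{theorem}

The excess comes from the points of rank less than $m$. Our next result determines what is left when all of these are removed. We let $c(H)$ denote Peyre's constant, normalised as the predicted leading coefficient of the height zeta function at $s=1$.

\begin{theorem}\label{thm:fullrank}
Suppose that $2\leq m\leq n$, and let $H$ be as in \eqref{height}. Then $N(\mathcal{R}_m,B)\ll B\log B$, and
$$\lim_{s\to1^+}(s-1)^2Z_H(\mathcal{R}_m,s)=\begin{cases}c(H),&\text{if }n>m,\\ c(H)/(n+1),&\text{if }n=m.\end{cases}$$
\end{theorem}

Thus for $n>m\geq3$, Peyre's prediction is correct outside an explicit exceptional set which is not thin. For $n=m$, too few points remain, and this has the following consequence.

\begin{corollary}\label{cor:none}
Suppose that $n=m$. Then there is a second anticanonical height $H'$ on $X_{n,m}$ such that no subset $S\subseteq X_{n,m}(K)$ satisfies both
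$$\lim_{s\to1^+}(s-1)^2Z_H(S,s)=c(H)\quad\text{and}\quad\lim_{s\to1^+}(s-1)^2Z_{H'}(S,s)=c(H').$$
\end{corollary}

The corollary applies in particular to the Fano threefold $X_{2,2}$ in characteristic $2$, which is one of the wild conic bundles of \cite{MS}. The principle that a deficit in the leading constant cannot be cured by discarding points is used by Shute \cite{Shu} for Campana points. Shute also observes that the constant for a single height can be adjusted by discarding only part of an accumulating set, which is why we work with two heights.

\begin{remark}
The equations of $Y_{N,m}$ and $X_{n,m}$ lie in the ideal generated by the $p$-th powers of the variables, so by Fedder's criterion these varieties are not $F$-split. Our results therefore do not contradict the conjectures of \cite{LT1} and \cite{Tan} for globally $F$-regular varieties. They show that this hypothesis cannot be dropped, whichever thin set is removed. We make no claim about number fields.
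\end{remark}

We now summarise the proofs. As in \cite{BT} and \cite{LT2}, the lower bounds come from infinitely many subvarieties, each of which has too many points. Ours are linear spaces, and they move in a single algebraic family. The function field of $X$ is algebraically closed in that of the family, although the extension is not separable, and we show in Section \ref{sec:thin} that no thin set can absorb such a family. For Theorem \ref{thm:fullrank}, we interpret \eqref{decomposition} in terms of Frobenius pushforwards of line bundles. This reduces the problem to counting maps between vector bundles on a curve. We collect the necessary estimates in Section \ref{sec:bundles} and apply them in Section \ref{sec:incidence}.

\section{The Manin--Peyre conjecture over function fields}\label{sec:conjecture}

In this section, we fix our notation and state the conjecture. Let $K$ be the function field of a smooth, projective, geometrically connected curve $C$ of genus $g$ over $\F_q$. For a place $v$, we write $K_v$ for the completion and $\F_v$ for the residue field. We put $q_v=\#\F_v$ and normalise $|\cdot|_v$ so that a uniformiser has absolute value $q_v^{-1}$. The height of $x\in\PP^n(K)$ is $H(x)=\prod_v\max_i|x_i|_v$. There are $h_K$ line bundles of each degree on $C$, where $h_K$ is the class number, and the zeta function $\zeta$ of $K$ has residue
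$$\gamma_K=\frac{h_Kq^{1-g}}{(q-1)\log q}$$
at $s=1$. All varieties are assumed to be integral.

\begin{definition}
Let $X$ be a projective variety over $K$. A subset of $X(K)$ is \textit{thin} if it is contained in a finite union of sets $f(V(K))$, where $f\colon V\to X$ is a morphism of projective varieties which is generically finite onto its image and is not birational onto $X$.
\end{definition}

This is the definition used in \cite{LT1}. Inseparable maps $f$ are allowed, which only strengthens our theorems.

Let $X$ be a smooth Fano variety of Picard rank $\rho$. An adelic metric on the anticanonical bundle determines a height $H$ and measures $\omega_{H,v}$ on the spaces $X(K_v)$, as described in \cite{Pey95} and \cite{Pey12}. In local coordinates, $\omega_{H,v}$ is a Haar measure multiplied by a positive continuous function. If the metric at $v$ comes from a smooth projective model, then $\omega_{H,v}$ has total mass $\#X(\F_v)q_v^{-\dim X}$. If the local height at $v$ is multiplied by a positive continuous function, then $\omega_{H,v}$ is divided by that function.

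We shall only need Peyre's constant when $X$ is rational over $K$ and $\Pic(X)=\Pic(X_{\overline K})$ is free. In this case there is no contribution from the Brauer group, and
\begin{equation}\label{peyre}
c(H)=\alpha^*(X)\,\gamma_K^{\rho}\,q^{(1-g)\dim X}\prod_v(1-q_v^{-1})^{\rho}\,\omega_{H,v}(X(K_v)),
\end{equation}
where $\alpha^*(X)$ is the integral of $e^{-\langle -K_X,\cdot\rangle}$ over the dual of the effective cone. Since heights over $K$ take a sparse set of values, counting functions oscillate, and it is customary to state the conjecture using the height zeta function.

\begin{conjecture}[Thin set version of the Manin--Peyre conjecture]\label{conj}
Let $X$ be a smooth Fano variety over $K$ such that $X(K)$ is not thin. Then there is a thin set $\mathcal{T}$ such that for every anticanonical height $H$,
\begin{enumerate}
\item the series $Z_H(X(K)\setminus\mathcal{T},s)$ converges for $s>1$, and
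\item $(s-1)^{\rho}Z_H(X(K)\setminus\mathcal{T},s)\to c(H)$ as $s\to1^+$.
\end{enumerate}
\end{conjecture}

Part (1) says that $N(X(K)\setminus\mathcal{T},B)\ll_\eps B^{1+\eps}$ for all $\eps>0$. Theorems \ref{thm:fermat} and \ref{thm:lowrank} disprove it, and they also show that $X(K)$ is not thin in these examples. Corollary \ref{cor:none} shows that part (2) is false even if $\mathcal{T}$ is allowed to be an arbitrary set.

\section{Thin sets}\label{sec:thin}

In this section, we give a criterion for a family of linear spaces to escape every thin set. We begin with a form of Hilbert's irreducibility theorem. The separable case is classical, and we follow the argument of \cite[Sections 3.5 and 3.6]{Ser}.

\begin{lemma}\label{lem:hilbert}
Let $P\in K[u_1,\ldots,u_k][T]$ be monic in $T$ and irreducible over $K(\bu)$. Suppose that $P$ is either separable of degree at least $2$, or of the form $T^p-f(\bu)$. Then the set
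$$\mathcal{Z}=\{\bu\in K^k: P(\bu,T)\text{ has a root in }K\}$$
is nowhere dense in $\prod_vK_v^k$ for the product topology. The same is true of the set of $K$-points of a proper closed subset of $\A^k$.
\end{lemma}

\begin{proof}
It suffices to find infinitely many places $v$ for which some non-empty open subset of $K_v^k$ avoids the set in question. For a proper closed subset, every place will do.

Suppose that $P$ is separable. If $P$ is not absolutely irreducible, then the variety $P=0$ has no smooth $K$-point, and so the discriminant of $P$ vanishes on $\mathcal{Z}$. Otherwise, let $L$ be the splitting field of $P$ over $K(\bu)$, and let $K'$ be the algebraic closure of $K$ in $L$. The group $\operatorname{Gal}(L/K'(\bu))$ acts transitively on the roots, and so by Jordan's theorem it has an element fixing no root. Let $v$ be a place of sufficiently large degree which splits completely in the separable extension $K'$. By the Chebotarev theorem for varieties over finite fields, there is a point $\overline{\bu}\in\F_v^k$ for which $P(\overline{\bu},T)$ has no root in $\F_v$. Since $P$ is monic, the residue class of $\overline{\bu}$ avoids $\mathcal{Z}$.

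Now suppose that $P=T^p-f$. The set $K_v^p$ of $p$-th powers is closed in $K_v$ and meets $K$ in $K^p$. Hence it is enough to find one $\bu\in K^k$ with $f(\bu)\notin K^p$. Let $D=\mathrm{d}/\mathrm{d}t$, whose kernel is $K^p$, and let $f^D$ be obtained by applying $D$ to the coefficients of $f$. For $\bu=\ba^{(p)}+t\bb^{(p)}$, we have $D\bu=\bb^{(p)}$ and
$$D(f(\bu))=f^D(\bu)+\sum_i\frac{\partial f}{\partial u_i}(\bu)\,Du_i.$$
The pairs $(\bu,D\bu)$ are Zariski dense in $\A^{2k}$. If the left hand side were always zero, then $f^D$ and all the $\partial f/\partial u_i$ would vanish identically. Then $f$ would be a $p$-th power, contrary to the irreducibility of $P$.
\end{proof}

\begin{proposition}\label{prop:escape}
Let $X$ be a smooth Fano variety over $K$, let $U$ be a non-empty open subset of an affine space, and let $\varphi\colon U\times\PP^r\to X$ be a dominant morphism, where $r\geq1$. Suppose that
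\begin{enumerate}
\item $K(X)$ is algebraically closed in $K(U\times\PP^r)$, and
\item for each $w\in U(K)$, the map $\varphi(w,\cdot)$ is injective and pulls $-K_X$ back to $\OO(\delta)$.
\end{enumerate}
Then $N(X(K)\setminus\mathcal{T},B)\gg B^{(r+1)/\delta}$ for every thin set $\mathcal{T}$.
\end{proposition}

\begin{proof}
Every nontrivial finite extension of $K(X)$ contains an element whose minimal polynomial is either separable of degree at least $2$, or of the form $T^p-f$. Hence there are finitely many such polynomials $P_i\in K(X)[T]$, and a dense open subset of $X$ on which their coefficients are regular, such that at each point of $\mathcal{T}$ in this open subset some $P_i$ acquires a root in $K$.

The coefficients of a monic factor of $P_i$ are algebraic over $K(X)$. By (1), the $P_i$ therefore remain irreducible over $K(U\times\A^r)$. After rescaling $T$ to clear denominators, we may apply Lemma \ref{lem:hilbert}. A finite union of nowhere dense sets is nowhere dense. Thus there are a finite non-empty set of places $\Sigma$ and non-empty open sets
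$$\Omega_1\subseteq\prod_{v\in\Sigma}U(K_v),\qquad\Omega_2\subseteq\prod_{v\in\Sigma}\PP^r(K_v),$$
such that no $K$-point in $\Omega_1\times\Omega_2$ is mapped into $\mathcal{T}$. By weak approximation, we may fix $w\in U(K)\cap\Omega_1$.

The group $\SL_{r+1}(K)$ is dense in $\prod_{v\in\Sigma}\SL_{r+1}(K_v)$, which acts transitively on the compact space $\prod_{v\in\Sigma}\PP^r(K_v)$. Hence finitely many $\SL_{r+1}(K)$-translates of $\Omega_2$ cover this space. Each translation changes heights by a bounded factor, and $\PP^r(K)$ has $\gg R^{r+1}$ points of height at most $R$ (see \cite{Wan}, or \eqref{lines} below). It follows that $\gg R^{r+1}$ of these points $z$ lie in $\Omega_2$ when $R$ is large. By (2), the points $\varphi(w,z)$ are distinct and have height $O_w(R^\delta)$, and none of them lies in $\mathcal{T}$.
\end{proof}

The next lemma will be used to check condition (1).

\begin{lemma}\label{lem:closed}
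Let $\psi\colon V\to Y$ be a dominant morphism of varieties over $K$, with $V$ smooth. Put $F=K(Y)$ and $E=K(V)$. Suppose that
\begin{enumerate}
\item some subvariety $V_0\subseteq V$ dominates $Y$, with $K(V_0)/F$ purely inseparable, and
\item the $F$-linear map $\psi^*\colon\Omega_{F/K}\to\Omega_{E/K}$ is injective.
\end{enumerate}
Then $F$ is algebraically closed in $E$.
\end{lemma}

\begin{proof}
Let $F'$ be the algebraic closure of $F$ in $E$. The local ring of $V$ at the generic point of $V_0$ is integrally closed and contains $F$, so it contains $F'$. Hence $F'$ embeds in $K(V_0)$ and is purely inseparable over $F$. If $F'\neq F$, then some $f\in F\setminus F^p$ is a $p$-th power in $E$. Its absolute differential $\mathrm{d}f\in\Omega_{F/\F_p}$ is nonzero, but vanishes in $\Omega_{E/\F_p}$. By (2), it vanishes in $\Omega_{F/K}$, and so $\mathrm{d}f=c\,\mathrm{d}t$ for some $c\in F^\times$. However, $\mathrm{d}t\neq0$ in $\Omega_{E/\F_p}$, because $E/K$ is separable. This is a contradiction.
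\end{proof}

Condition (2) is weaker than the separability of $E/F$, which would require injectivity on $E\otimes_F\Omega_{F/K}$.

\section{Proof of Theorem \ref{thm:fermat}}\label{sec:fermat}

Linear spaces on the hypersurfaces \eqref{hermitian} underlie Shioda's unirationality construction \cite{Shi}, and they are studied systematically by Cheng \cite{Che}. We shall write down an explicit rational family of linear spaces of dimension $\ell-2$ to which Proposition \ref{prop:escape} applies. The hypotheses imply that $m\geq4$, $N\geq6$ and $\ell\geq3$. We give the argument for odd $N$. For even $N$, one sets $z=c_2=0$ throughout and omits their differentials.

For $\bxi\in\A^\ell$, we write $\bxi_j=\bxi^{(m^j)}$. We recall that the Moore determinant $\det(\bxi_0,\bxi_2,\ldots,\bxi_{2\ell-2})$ is a nonzero polynomial in $\bxi$. Let $U$ be the non-empty open set of all $(\bxi,c_0,c_1,c_2)$ for which $\bxi_0,\bxi_2,\bxi_4$ are linearly independent, and put $\gamma=c_0^m+c_2^{m+1}$. Let $V\subset U\times\A^2\times\A^\ell$ be defined by the following equations, which are linear in the last coordinates $(\lambda_0,\lambda_1,\by)$:
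\begin{align}
\bxi_0\cdot\by&=\lambda_0c_0+\lambda_1c_1,\label{eq0}\\
\bxi_2\cdot\by&=-\lambda_0\gamma+\lambda_1\gamma^m,\label{eq2}\\
\bxi_4\cdot\by&=-\lambda_0c_1^m-\lambda_1\gamma^{m^2}.\label{eq4}
\end{align}
Then $V$ is a vector bundle of rank $\ell-1$ over $U$. In particular, it is smooth of dimension $N+1$. On $V$, we define
\begin{equation}\label{xz}
\bx=\lambda_0\bxi_1+\lambda_1\bxi_3,\qquad z=\lambda_0c_2.
\end{equation}
Substituting \eqref{eq0}--\eqref{eq4}, we find that
\begin{align*}
\bx\cdot\by^{(m)}+\bx^{(m)}\cdot\by
&=\lambda_0(\bxi_0\cdot\by)^m+\lambda_1(\bxi_2\cdot\by)^m+\lambda_0^m(\bxi_2\cdot\by)+\lambda_1^m(\bxi_4\cdot\by)\\
&=\lambda_0^{m+1}(c_0^m-\gamma)=-z^{m+1}.
\end{align*}
Therefore $(\bx,\by,z)$ defines a morphism $\psi\colon V\to Y$, where $Y\subset\A^N$ is the affine cone over $Y_{N,m}$. Since $\bxi_1$ and $\bxi_3$ are linearly independent, $\psi$ is linear and injective on each fibre of $V\to U$. We put $F=K(Y)$ and $E=K(V)$, and proceed to verify the hypotheses of Lemma \ref{lem:closed}.

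\begin{lemma}\label{lem:section}
The subvariety $V_0=\{\lambda_0=1,\lambda_1=0\}$ of $V$ dominates $Y$, and $K(V_0)/F$ is purely inseparable.
\end{lemma}

\begin{proof}
As an affine bundle over $U$, the scheme $V_0$ is integral. Let $(\bx,\by,z)$ be a geometric point of the dense open subset of $Y$ on which $\bx,\bx^{(m^2)},\bx^{(m^4)}$ are linearly independent. A point of $V_0$ above it must have $\bxi=\bx^{(1/m)}$, $c_2=z$, $c_0=\bxi_0\cdot\by$ and $c_1^m=-\bxi_4\cdot\by$. With these values, the remaining equation \eqref{eq2} is exactly \eqref{hermitian}. Hence there is precisely one such point, and the lemma follows.
\end{proof}

Let $\overline F$ be the algebraic closure of $F$ in an algebraic closure of $E$.

\begin{lemma}\label{lem:independent}
The coordinates of $\bxi_1$ are linearly independent over $\overline F$.
\end{lemma}

\begin{proof}
By \eqref{xz}, the elements $c_2$ and $\bxi$ are algebraic over $F(\lambda_0,\lambda_1)$. By \eqref{eq2}, so are $\gamma$ and $c_0$, and by \eqref{eq0}, so is $c_1$. Since $\dim V-\dim Y=2$, it follows that $\lambda_0,\lambda_1$ are algebraically independent over $\overline F$. The relation
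\begin{equation}\label{relation}
\lambda_0\bxi_1+\lambda_1\bxi_1^{(m^2)}=\bx
\end{equation}
shows that the coordinates of $\bxi_1$ are separable over $\overline F(\lambda_0,\lambda_1)$. The derivation $\partial=\partial/\partial\lambda_1$ therefore extends to the field that they generate, and we obtain $\lambda_0\partial\bxi_1+\bxi_1^{(m^2)}=0$.

Suppose that $\ba\cdot\bxi_1=0$, with $\ba\in\overline F^{\ell}$. Applying $\partial$ gives $\ba\cdot\bxi_1^{(m^2)}=0$. This implies both that $\ba\cdot\bx=0$, by \eqref{relation}, and that $\ba^{(1/m^2)}\cdot\bxi_1=0$. By induction, $\ba^{(1/m^{2j})}\cdot\bx=0$, or equivalently $\ba\cdot\bx^{(m^{2j})}=0$, for every $j\geq0$. The coordinates of $\bx$ are algebraically independent over $K$, so their Moore determinant is nonzero. Hence $\ba=\mathbf{0}$.
\end{proof}

\begin{lemma}\label{lem:forms}
The map $\psi^*\colon\Omega_{F/K}\to\Omega_{E/K}$ is injective.
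\end{lemma}

\begin{proof}
Suppose that $\eta=\ba\cdot\mathrm{d}\bx+\bb\cdot\mathrm{d}\by+\nu\,\mathrm{d}z$ has coefficients in $F$ and satisfies $\psi^*\eta=0$. We evaluate $\psi^*\eta$ on tangent vectors at the generic point of $V$, whose components we denote by dots. We only use vectors with $\dot{\bxi}=\mathbf{0}$ and $\dot c_0=0$. The linearisation of \eqref{eq0} can always be solved for $\dot c_1$, which occurs in no other linearised equation and does not occur in $\psi^*\eta$. Thus $\dot\lambda_0,\dot\lambda_1,\dot c_2$ are arbitrary, and the only conditions on $\dot{\by}$ are that $\bxi_2\cdot\dot{\by}$ and $\bxi_4\cdot\dot{\by}$ equal certain linear forms in $\dot\lambda_0,\dot\lambda_1,\dot c_2$.

We first take $\dot\lambda_0=\dot\lambda_1=\dot c_2=0$. Then $\dot{\bx}=\mathbf{0}$ and $\dot z=0$, and we deduce that $\bb$ lies in the plane $\Pi\subset E^\ell$ spanned by $\bxi_2$ and $\bxi_4$. This plane also contains $\bx^{(m)}$. If $\bb$ is not proportional to $\bx^{(m)}$, then $\Pi$ is defined over $F$. So too is its Frobenius twist, spanned by $\bxi_4$ and $\bxi_6$, and hence so is the intersection of these two planes, which is the line spanned by $\bxi_4$. The ratios of the coordinates of $\bxi_1$ then lie in $\overline F$, contradicting Lemma \ref{lem:independent}.

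Therefore $\bb\in F\bx^{(m)}$. In $\Omega_{F/K}$ we have the relation
$$\by^{(m)}\cdot\mathrm{d}\bx+\bx^{(m)}\cdot\mathrm{d}\by+z^m\,\mathrm{d}z=0,$$
and so we may assume that $\bb=\mathbf{0}$. Then
$$\ba\cdot(\dot\lambda_0\bxi_1+\dot\lambda_1\bxi_3)+\nu(\dot\lambda_0c_2+\lambda_0\dot c_2)=0$$
for all $\dot\lambda_0,\dot\lambda_1,\dot c_2$. It follows that $\nu=0$ and $\ba\cdot\bxi_1=0$. By Lemma \ref{lem:independent}, we have $\ba=\mathbf{0}$, and so $\eta=0$.
\end{proof}

We can now complete the proof of Theorem \ref{thm:fermat}. By Lemmas \ref{lem:closed}, \ref{lem:section} and \ref{lem:forms}, the field $F$ is algebraically closed in $E$. Since $F$ is purely transcendental over $K(Y_{N,m})$, the latter field is also algebraically closed in $E$. We shrink $U$ so that $V$ becomes trivial and pass to projective spaces. This gives a dominant morphism $U\times\PP^{\ell-2}\to Y_{N,m}$ which is a linear embedding on each fibre, with $K(U\times\PP^{\ell-2})\subset E$. The anticanonical bundle of $Y_{N,m}$ is $\OO(N-m-1)$, and so Proposition \ref{prop:escape} gives the exponent $A=(\ell-1)/(N-m-1)$. Finally, $A>1$ if and only if $\lceil N/2\rceil<m$, that is, $N\leq2m-2$.\qed

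\section{Counting maps between vector bundles}\label{sec:bundles}

The estimates in this section rest on Siegel's mean value argument and M\"obius inversion. Related counting results for subspaces are due to Thunder \cite{Thu}. We include proofs in order to obtain the uniformity that we need.

Let $A$ and $E$ be vector bundles on $C$ of ranks $r$ and $k$. We write $\mu(A)=\deg(A)/r$ for the slope. By the Riemann--Roch theorem,
$$\chi(A,E):=\dim\Hom(A,E)-\dim\Ext^1(A,E)=r\deg E-k\deg A+rk(1-g).$$
We let $\Inj(A,E)$ be the set of injective maps of sheaves $A\to E$, and $\Sat(A,E)$ the set of those whose image is a subbundle.

\begin{definition}
A set of isomorphism classes of vector bundles of a given rank is \textit{bounded} if it is finite up to tensoring with line bundles.
\end{definition}

Implied constants may depend on $K$, the ranks, and any bounded sets under discussion. If $A$ and $E$ range over bounded sets, then so does $A^\vee\otimes E$. Consequently,
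\begin{equation}\label{ext}
\dim\Ext^1(A,E)=O(1)\quad\text{whenever }\mu(E)\geq\mu(A),
\end{equation}
and $\Ext^1(A,E)=0$ once $\mu(E)-\mu(A)$ is sufficiently large. If $A$ ranges over a bounded set and $E$ is arbitrary, then
\begin{equation}\label{surj}
\#\Hom(A,E)\ll q^{\chi(A,E)}\quad\text{if some map $A\to E$ is generically surjective.}
\end{equation}
Indeed, $\Ext^1(A,\cdot)$ is right exact and vanishes on torsion sheaves, so that $\Ext^1(A,E)$ is then a quotient of $\Ext^1(A,A)$.

\begin{lemma}\label{lem:flags}
Let $E$ range over a bounded set. Consider the flags of subbundles $0=E_0\subset E_1\subset\cdots\subset E_l=E$ for which $E_i/E_{i-1}$ has rank $r_i\geq1$ and degree $d_i$, and put $\Delta=\sum_{i<j}(r_id_j-r_jd_i)$.
\begin{enumerate}
\item The number of such flags is $O(q^\Delta)$.
\item For each $\eps>0$ there are bounded sets, independent of the degrees, such that for all but at most $\eps q^\Delta$ of the flags, the quotients $E_i/E_{i-1}$ with $i\geq2$ lie in these sets.
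\end{enumerate}
Both statements remain true, uniformly in the bundle $A$, if we count flags together with an isomorphism $A\to E_1$.
\end{lemma}

\begin{proof}
Extensions of $A_2$ by $A_1$ are classified by $\Ext^1(A_2,A_1)$, and each has automorphism group $\Hom(A_2,A_1)$. By induction on $l$, this gives the standard identity
$$\sum_{E'}\frac{\#\{\text{flags in $E'$ with quotients isomorphic to }A_1,\ldots,A_l\}}{\#\Aut E'}=\frac{q^{-\sum_{i<j}\chi(A_j,A_i)}}{\prod_i\#\Aut A_i},$$
where $E'$ runs over isomorphism classes of vector bundles. We retain only the term $E'=E$, for which $\#\Aut E=O(1)$. Hence $E$ has $O(q^\Delta/\prod_i\#\Aut A_i)$ flags with the given quotients.

By Siegel's mass formula (see \cite{HN}), the sum of $1/\#\Aut A_i$ over all bundles $A_i$ of a given rank and degree is finite. Up to tensoring with line bundles, there are only $r_i$ degrees to consider. The sum is therefore $O(1)$, and the contribution from outside a suitable bounded set is as small as we please, uniformly in $d_i$. Summing over the $A_i$ proves (1) and (2). For the last assertion, we take $A_1=A$ and multiply by $\#\Aut A$, instead of summing over $A_1$.
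\end{proof}

An \textit{overbundle} of $A$ is a coherent sheaf $A'$ with $A\subseteq A'\subset A\otimes K$. We write $e(A')=\deg A'-\deg A$. Taking the saturation of the image shows that
\begin{equation}\label{saturate}
\#\Inj(A,E)=\sum_{A'}\#\Sat(A',E),
\end{equation}
where $A'$ runs over the overbundles of $A$. Counting lattices at each place by their Hermite normal forms gives
\begin{equation}\label{hey}
\sum_{A'}q^{-se(A')}=\prod_{i=0}^{r-1}\zeta(s-i)\qquad(s>r).
\end{equation}

\begin{lemma}\label{lem:maps}
Let $A$ and $E$ range over bounded sets of ranks $r\leq k$. As $\mu(E)-\mu(A)\to\infty$, we have $\#\Inj(A,E)\sim q^{\chi(A,E)}$. If $r<k$, we also have
$$\#\Sat(A,E)\sim q^{\chi(A,E)}\prod_{i=0}^{r-1}\zeta(k-i)^{-1}.$$
\end{lemma}

\begin{proof}
Fix a place $v$. When $\mu(E)-\mu(A)$ is large, we have $\Ext^1(A,E(-v))=0$. Then $\Hom(A,E)$ has $q^{\chi(A,E)}$ elements, and restriction to the fibre at $v$ maps it onto the space of $k\times r$ matrices over $\F_v$. A proportion $1-O(q_v^{-1})$ of these matrices have rank $r$. Since $q_v$ can be taken arbitrarily large, the first claim follows.

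Now let $r<k$. Inverting \eqref{saturate} gives
$$\#\Sat(A,E)=\sum_{A'}\Mob(A'/A)\,\#\Inj(A',E).$$
Here the M\"obius function equals $\prod_v(-1)^{j_v}q_v^{j_v(j_v-1)/2}$ if $A'/A\cong\bigoplus_v\F_v^{j_v}$, and is zero otherwise. By the $q$-binomial theorem,
$$\sum_{A'}\Mob(A'/A)q^{-ke(A')}=\prod_v\prod_{i=0}^{r-1}(1-q_v^{i-k}).$$
The sum of the absolute values of the terms is $\prod_v\prod_i(1+q_v^{i-k})$, which is finite. We have $\chi(A',E)=\chi(A,E)-ke(A')$. Lemma \ref{lem:flags} shows that $\#\Sat(A'',E)\ll q^{\chi(A'',E)}$ for every bundle $A''$ of rank $r$, and so $\#\Inj(A',E)\ll q^{\chi(A',E)}$ uniformly in $A'$, by \eqref{saturate} and \eqref{hey}. The overbundles with $e(A')$ below a fixed limit form a bounded set, so the first claim applies to them. The result follows by dominated convergence.
\end{proof}

In particular, if $E$ ranges over a bounded set of rank $k\geq2$, then
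\begin{equation}\label{lines}
\#\{\text{line subbundles of $E$ of degree }-a\}\sim\frac{h_K\,q^{\deg E+k(a+1-g)}}{(q-1)\zeta(k)}
\end{equation}
as $\mu(E)+a\to\infty$.

\section{Rational points on twisted incidence varieties}\label{sec:incidence}

Throughout this section, $X=X_{n,m}$ with $2\leq m\leq n$, and $H$ is given by \eqref{height}. We compute $c(H)$ in Section \ref{sub:constant} and express the counting problem in terms of vector bundles in Section \ref{sub:frobenius}. We prove Theorem \ref{thm:lowrank} in Section \ref{sub:low}. We count the points of full rank in Section \ref{sub:full}, and deduce Theorem \ref{thm:fullrank} and Corollary \ref{cor:none} in Section \ref{sub:compare}.

\subsection{The constant from the Manin--Peyre conjecture}\label{sub:constant}
Since $X$ is a $\PP^{n-1}$-bundle over $\PP^n$, it has dimension $2n-1$, and its Picard group is freely generated by the two hyperplane classes. Neither class is big, so they also generate the effective cone. By adjunction, $-K_X=\OO(n+1-m,n)$, whence $\alpha^*(X)=1/(n(n+1-m))$. Moreover,
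$$(1-q_v^{-1})^2\,\frac{\#X(\F_v)}{q_v^{2n-1}}=(1-q_v^{-n})(1-q_v^{-n-1}).$$
We conclude from \eqref{peyre} that
\begin{equation}\label{kappa}
c(H)=\frac{\kappa}{n(n+1-m)(\log q)^2},\qquad\text{where }\kappa=\frac{h_K^2\,q^{(2n+1)(1-g)}}{(q-1)^2\zeta(n)\zeta(n+1)}.
\end{equation}

\subsection{The Frobenius pushforward}\label{sub:frobenius}
For a subspace $W\subseteq K^{n+1}$, let $W^{(m)}$ be the span of the vectors $\bw^{(m)}$ with $\bw\in W$. Let $W(y)$ be the span of the vectors $\bw_j$ in \eqref{decomposition}. It is the smallest subspace $W$ with $\by\in W^{(m)}$, and so it depends only on the point $y\in\PP^n(K)$. Since $\bx^{(m)}\cdot\by=\sum_jt^j(\bx\cdot\bw_j)^m$, we have
\begin{equation}\label{incidence}
(x,y)\in X(K)\iff W(y)\subseteq\bx^\perp.
\end{equation}
We define
$$R_r(a,b)=\#\{(x,y)\in\mathcal{R}_r: H(x)=q^a,\ H(y)=q^b\}.$$

Subspaces of $K^{n+1}$ correspond to subbundles of $\OO_C^{n+1}$. If $H(x)=q^a$, then $x$ spans a line subbundle $L_x$ of degree $-a$. The hyperplane $\bx^\perp$ corresponds to the subbundle $E_x=(\OO_C^{n+1}/L_x)^\vee$, which has rank $n$ and degree $-a$. A point $y$ of height $q^b$ is given by a line bundle $L$ of degree $b$ and a nowhere vanishing section of $L^{\oplus(n+1)}$, the latter being unique up to $\F_q^\times$.

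Let $\Fr\colon C\to C$ be the power of the absolute Frobenius morphism which raises functions to the power $m$. It is finite and flat of degree $m$. We define
$$V_L=(\Fr_*L)^\vee.$$
This is a vector bundle of rank $m$. The sheaves $L$ and $\Fr_*L$ have the same cohomology groups, and so by the Riemann--Roch theorem,
\begin{equation}\label{degree}
-\deg V_L=\deg L+(m-1)(g-1).
\end{equation}
For any line bundle $M$, the projection formula gives $V_{L\otimes M^{\otimes m}}\cong V_L\otimes M^{-1}$. Since $\Pic(C)/m\Pic(C)$ is finite, the bundles $V_L$ form a bounded set. For any subbundle $\mathcal{W}\subseteq\OO_C^{n+1}$, the projection formula also gives a natural bijection
\begin{equation}\label{adjunction}
H^0(C,L\otimes\Fr^*\mathcal{W})=H^0(C,\Fr_*L\otimes\mathcal{W})=\Hom(V_L,\mathcal{W}).
\end{equation}
At the generic point, it sends $\sum_jt^j\bw_j^{(m)}$ to $\sum_jt^j\otimes\bw_j$. Hence a section representing the point $y$ corresponds to a map whose generic image is $W(y)$.

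\subsection{Points of small rank}\label{sub:low}

\begin{lemma}\label{lem:small}
For $1\leq r<m$, we have $N(\mathcal{R}_r,B)\ll B^{(n+1-r)/(n+1-m)}$.
\end{lemma}

\begin{proof}
A point counted by $R_r(a,b)$ determines a flag $\mathcal{W}\subset E_x\subset\OO_C^{n+1}$, where $\mathcal{W}$ has generic fibre $W(y)$. Write $\deg\mathcal{W}=-w$, so that $w\geq0$. The quotients of the flag have ranks $r,n-r,1$ and degrees $-w,w-a,a$. By Lemma \ref{lem:flags}, there are $O(q^{(n+1-r)a+nw})$ such flags.

For each flag, the points $y$ give distinct generically surjective maps $V_L\to\mathcal{W}$, where $L$ is one of the $h_K$ line bundles of degree $b$. By \eqref{surj} and \eqref{degree}, there are $O(q^{rb-mw})$ of them. In particular, there are none unless $w\leq rb/m+O(1)$. Since $n\geq m$, summing over $w$ gives
$$R_r(a,b)\ll(b+1)\,q^{(n+1-r)a+nrb/m}.$$
Put $\sigma=(n+1-r)/(n+1-m)>1$. Summing over $a$ and $b$ with $q^{(n+1-m)a+nb}\leq B$, we obtain
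$$N(\mathcal{R}_r,B)\ll B^\sigma\sum_{b\geq0}(b+1)q^{nb(r/m-\sigma)}\ll B^\sigma.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lowrank}]
Let $U$ be the set of $(\ba,\bb,\tau)\in\A^{n+1}\times\A^{n+1}\times\A^1$ for which $\ba$ and $\bb$ are linearly independent. The equations $\bx\cdot\ba=\bx\cdot\bb=0$ define a $\PP^{n-2}$-bundle over $U$, which becomes trivial after shrinking $U$. We map it to $X$ by
$$\varphi(\ba,\bb,\tau,x)=\bigl(x,[\ba^{(m)}+\tau\bb^{(m)}]\bigr).$$
Condition (2) of Proposition \ref{prop:escape} holds with $r=n-2$ and $\delta=n+1-m$.

To check dominance and condition (1), we set $x_0=1$ and eliminate $a_0,b_0,y_0$. We are led to the morphism
$$\psi\colon\A^{3n+1}\to\A^{2n},\qquad\bigl((x_i,a_i,b_i)_{1\leq i\leq n},\tau\bigr)\mapsto(x_i,y_i)_{1\leq i\leq n},\qquad y_i=a_i^m+\tau b_i^m.$$
The function field $E$ of the source is $K(U\times\PP^{n-2})$, and the function field $F$ of the target is purely transcendental over $K(X)$. The subvariety $b_1=\cdots=b_n=\tau=0$ satisfies the first hypothesis of Lemma \ref{lem:closed}. For $A_i,B_i\in F$, we have
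$$\psi^*\Bigl(\sum_iA_i\,\mathrm{d}x_i+\sum_iB_i\,\mathrm{d}y_i\Bigr)=\sum_iA_i\,\mathrm{d}x_i+\Bigl(\sum_iB_ib_i^m\Bigr)\mathrm{d}\tau.$$
The field $E$ has transcendence degree $n+1$ over $F$ and is algebraic over $F(b_1,\ldots,b_n,\tau)$. Hence the $b_i$ are algebraically independent over $F$, and the right hand side vanishes only if all the $A_i$ and $B_i$ do. By Lemma \ref{lem:closed}, the field $F$ is algebraically closed in $E$, and therefore so is $K(X)$. The lower bound now follows from Proposition \ref{prop:escape}.

By \eqref{incidence}, the set $\mathcal{R}_1$ is the image of the $K$-points of the variety $\{\bx\cdot\ba=0\}\subset\PP^n\times\PP^n$ under $(\bx,\ba)\mapsto(\bx,\ba^{(m)})$. This map is finite of degree $m^{n-1}$ onto $X$, and so $\mathcal{R}_1$ is thin. The upper bound follows from Lemma \ref{lem:small} for $2\leq r<m$, together with the estimate $N(\mathcal{R}_m,B)\ll B\log B$ from Theorem \ref{thm:fullrank}, which is proved independently below.
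\end{proof}

\subsection{The asymptotic formula for points of full rank}\label{sub:full}
Let $V$ be a vector bundle of rank $m$ and degree $-w$. We define
$$S(V,a)=\sum_{H(x)=q^a}\#\Sat(V,E_x),\qquad I(V,a)=\sum_{H(x)=q^a}\#\Inj(V,E_x),$$
and we put
$$Q(a,w)=q^{(n+1-m)a+nw},\qquad\kappa_0=\frac{h_K\,q^{(mn+n+1)(1-g)}}{(q-1)\zeta(n+1)}.$$
By \eqref{lines}, the number of points $x$ of height $q^a$ satisfies
\begin{equation}\label{points}
\#\{x: H(x)=q^a\}\sim\frac{h_K\,q^{(n+1)(a+1-g)}}{(q-1)\zeta(n+1)}.
\end{equation}
Since $\chi(V,E_x)=nw-ma+mn(1-g)$, the product of the right hand side with $q^{\chi(V,E_x)}$ is $\kappa_0Q(a,w)$.

\begin{lemma}\label{lem:S}
Suppose that $n>m$. Then $S(V,a)\ll Q(a,w)$ for all $V$. If $V$ ranges over a bounded set, then as $\min(a,w)\to\infty$, we have
$$S(V,a)\sim\kappa_1Q(a,w),\qquad\text{where }\kappa_1=\kappa_0\prod_{i=0}^{m-1}\zeta(n-i)^{-1}.$$
\end{lemma}

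\begin{proof}
We are counting pairs $(x,\iota)$ with $\iota\in\Sat(V,E_x)$. These are the same as flags $\iota(V)\subset E_x\subset\OO_C^{n+1}$ with a marked first step, and so the upper bound follows from Lemma \ref{lem:flags}. The middle quotient $G=E_x/\iota(V)$ has rank $n-m$ and degree $w-a$. Fix $\eps>0$. By the same lemma, $G$ lies in a bounded set depending on $\eps$ for all but at most $\eps Q(a,w)$ of the pairs. We call a pair \textit{good} if $G$ lies in this set. We also fix $\eps'>0$, and divide into two cases.\medskip

\noindent\textit{Case 1. $a\leq w$}: We choose $x$ first. Suppose that $x$ occurs in a good pair. Since $\mu(G)\geq0\geq\mu(V)$, it follows from \eqref{ext} that
$$\dim\Ext^1(V,E_x)\leq\dim\Ext^1(V,V)+\dim\Ext^1(V,G)=O_\eps(1).$$
Hence $x$ occurs in $O_\eps(q^{nw-ma})$ pairs altogether. By Lemma \ref{lem:flags}, there is a bounded set which contains $E_x$ for all but at most $\eps'q^{(n+1)a}$ of the points $x$. The exceptional points therefore account for at most $(\eps+O_\eps(\eps'))Q(a,w)$ pairs. For the other points, we have
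$$\mu(E_x)-\mu(V)=\frac wm-\frac an\geq w\Bigl(\frac1m-\frac1n\Bigr)\to\infty.$$
By Lemma \ref{lem:maps} and \eqref{points}, they account for $(\kappa_1+O(\eps')+o(1))Q(a,w)$ pairs.\medskip

\noindent\textit{Case 2. $a>w$}: This time we choose $\iota\in\Sat(V,\OO_C^{n+1})$ first. By Lemma \ref{lem:maps}, the number of choices is asymptotic to
\begin{equation}\label{iota}
q^{(n+1)w+m(n+1)(1-g)}\prod_{i=0}^{m-1}\zeta(n+1-i)^{-1}.
\end{equation}
The bundle $F_\iota=(\OO_C^{n+1}/\iota(V))^\vee$ has rank $n+1-m\geq2$ and degree $-w$. The points $x$ which can be paired with $\iota$ correspond to its line subbundles of degree $-a$. If $(x,\iota)$ is good, then there is an exact sequence
$$0\to L_x\to F_\iota\to G^\vee\to0,$$
with $\mu(G^\vee)>0$. By \eqref{ext}, we have $\dim\Ext^1(A,F_\iota)=O_\eps(1)$ for every line bundle $A$ of degree $-a$. Hence $\iota$ occurs in $O_\eps(q^{(n+1-m)a-w})$ pairs altogether. By Lemma \ref{lem:flags}, there is a bounded set which contains $F_\iota$ for all but at most $\eps'q^{(n+1)w}$ of the maps $\iota$. Again, the exceptions account for at most $(\eps+O_\eps(\eps'))Q(a,w)$ pairs. For every other $\iota$, we have $\mu(F_\iota)+a\geq a/2\to\infty$, and so by \eqref{lines} the number of points $x$ is asymptotic to
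\begin{equation}\label{xgiveniota}
\frac{h_K\,q^{-w+(n+1-m)(a+1-g)}}{(q-1)\zeta(n+1-m)}.
\end{equation}
The product of \eqref{iota} and \eqref{xgiveniota} is $\kappa_1Q(a,w)$.\medskip

In both cases, $S(V,a)/Q(a,w)=\kappa_1+O(\eps)+O_\eps(\eps')+o(1)$. We let $\eps'\to0$ and then $\eps\to0$.
\end{proof}

We shall say that a pair $(a,w)$ \textit{tends to infinity admissibly} if $\min(a,w)\to\infty$ in the case $n>m$, and if $\min(a,w-a)\to\infty$ in the case $n=m$. This notion is unaffected by bounded changes in $w$.

\begin{lemma}\label{lem:I}
Let $V$ range over a bounded set. Then $I(V,a)\ll Q(a,w)$, and $I(V,a)\sim\kappa_0Q(a,w)$ as $(a,w)$ tends to infinity admissibly. If $n=m$ and $a>w$, then $I(V,a)=0$.
\end{lemma}

\begin{proof}
Suppose that $n>m$. By \eqref{saturate}, we have $I(V,a)=\sum_{V'}S(V',a)$, where $V'$ runs over the overbundles of $V$. Since $Q(a,w-e(V'))=q^{-ne(V')}Q(a,w)$, both claims follow from Lemma \ref{lem:S}, the identity \eqref{hey} with $s=n$, and dominated convergence.

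Suppose that $n=m$. An injective map $V\to E_x$ is now generically surjective. Its existence forces $-w\leq-a$, and by \eqref{surj} we have $\#\Inj(V,E_x)\ll q^{\chi(V,E_x)}$ for every $x$. This gives the upper bound. By Lemma \ref{lem:flags}, it also shows that the points $x$ for which $E_x$ lies outside a suitable bounded set contribute $O(\eps Q(a,w))$. For the other points, we have $\mu(E_x)-\mu(V)=(w-a)/n\to\infty$. The asymptotic formula follows from Lemma \ref{lem:maps} and \eqref{points}.
\end{proof}

\begin{proposition}\label{prop:R}
We have $R_m(a,b)\ll Q(a,b)$, and $R_m(a,b)\sim\kappa Q(a,b)$ as $(a,b)$ tends to infinity admissibly. If $n=m$, then $R_m(a,b)=0$ for $a>b+(m-1)(g-1)$.
\end{proposition}

\begin{proof}
Let
$$R^*(a,b)=\frac1{q-1}\sum_{\deg L=b}I(V_L,a).$$
A line bundle $L$ of degree $b$, together with a nonzero section of $L^{\oplus(n+1)}$ up to $\F_q^\times$, is the same as an effective divisor $D$ and a point $y$ of height $q^{b-\deg D}$. Under \eqref{adjunction}, the section gives an injective map $V_L\to E_x$ if and only if $(x,y)\in\mathcal{R}_m$. Hence $R^*(a,b)=\sum_{D\geq0}R_m(a,b-\deg D)$, and so
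\begin{equation}\label{mobius}
R_m(a,b)=\sum_{D\geq0}\Mob(\OO_D)\,R^*(a,b-\deg D).
\end{equation}
By \eqref{degree} and Lemma \ref{lem:I}, the upper bound and the vanishing statement hold for $R^*$, and therefore for $R_m$. Moreover, as $(a,b)$ tends to infinity admissibly,
$$R^*(a,b)\sim\frac{h_K\kappa_0\,q^{n(m-1)(g-1)}}{q-1}\,Q(a,b)=\zeta(n)\kappa\,Q(a,b).$$
The series $\sum_D\Mob(\OO_D)q^{-n\deg D}$ converges absolutely to $1/\zeta(n)$. We conclude by applying dominated convergence to \eqref{mobius}.
\end{proof}

\subsection{Comparison with Peyre's constant}\label{sub:compare}

\begin{proof}[Proof of Theorem \ref{thm:fullrank}]
The points counted by $R_m(a,b)$ have anticanonical height $Q(a,b)$. The upper bound in Proposition \ref{prop:R} therefore gives $N(\mathcal{R}_m,B)\ll B\log B$. We have
$$Z_H(\mathcal{R}_m,s)=\sum_{a,b\geq0}\frac{R_m(a,b)}{Q(a,b)}\,q^{-(s-1)((n+1-m)a+nb)}.$$
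The terms for which one of $a$, $b$ or $|b-a|$ is below a fixed limit contribute $O(1/(s-1))$ as $s\to1^+$. If $n>m$, then Proposition \ref{prop:R} gives
$$Z_H(\mathcal{R}_m,s)\sim\kappa\sum_{a,b\geq0}q^{-(s-1)((n+1-m)a+nb)}\sim\frac{\kappa}{n(n+1-m)(s-1)^2(\log q)^2}.$$
If $n=m$, then only the range $b\geq a$ contributes to the main term. Writing $b=a+j$, we obtain
$$Z_H(\mathcal{R}_m,s)\sim\kappa\sum_{a,j\geq0}q^{-(s-1)((n+1)a+nj)}\sim\frac{\kappa}{n(n+1)(s-1)^2(\log q)^2}.$$
The theorem follows on comparing these expressions with \eqref{kappa}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:none}]
Let $n=m$ and fix a place $v$. The elements $1,t,\ldots,t^{m-1}$ also form a basis of $K_v$ over its subfield of $m$-th powers. Thus \eqref{decomposition} holds over $K_v$, with the $\bw_j$ depending continuously on $\by$, and the rank extends to $X(K_v)$. The set $\Delta_v\subset X(K_v)$ of points of rank less than $m$ is closed.

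We claim that $\Delta_v$ has measure zero. For fixed $x\in\PP^n(K_v)$, the map $\by\mapsto(\bw_0,\ldots,\bw_{m-1})$ is an isomorphism of locally compact groups from the hyperplane $\bx^{(m)}\cdot\by=0$ onto the product of $m$ copies of $\bx^\perp$. It therefore preserves sets of Haar measure zero. Since $\dim\bx^\perp=m$, the linearly dependent tuples form such a set. The claim follows from Fubini's theorem.

We may thus choose a compact open set $\Omega\supseteq\Delta_v$ which carries a proportion $\eps<1/2$ of the measure $\omega_{H,v}$. We define $H'$ by multiplying the local height at $v$ by $q_v$ on $\Omega$, and leaving it unchanged elsewhere. Then
$$c(H')=(1-\eps+\eps q_v^{-1})c(H).$$
For any $S\subseteq X(K)$, we have
$$Z_{H'}(S,s)-q_v^{-s}Z_H(S,s)=(1-q_v^{-s})Z_H(S\setminus\Omega,s).$$
If $S$ satisfied both of the formulas in the corollary, it would follow that
$$\lim_{s\to1^+}(s-1)^2Z_H(S\setminus\Omega,s)=(1-\eps)c(H)>\frac{c(H)}{n+1}.$$
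Since $S\setminus\Omega\subseteq\mathcal{R}_m$, this contradicts Theorem \ref{thm:fullrank}.
\end{proof}

\end{document}
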